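\documentclass[a4paper,12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,fullpage}
\usepackage{hyperref}

\newtheorem*{thm*}{Theorem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{assu}[thm]{Assumption}
\numberwithin{equation}{section}

\newcommand{\A}{\mathbb{A}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\mcC}{\mathcal{C}}
\newcommand{\mcF}{\mathcal{F}}
\newcommand{\mcN}{\mathcal{N}}
\newcommand{\mcO}{\mathcal{O}}
\newcommand{\mcT}{\mathcal{T}}
\newcommand{\mcU}{\mathcal{U}}
\newcommand{\mcX}{\mathcal{X}}
\newcommand{\mcY}{\mathcal{Y}}
\newcommand{\mfa}{\mathfrak{a}}
\newcommand{\mfm}{\mathfrak{m}}
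\newcommand{\mfp}{\mathfrak{p}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\pr}{pr}

\begin{document}
\title{$R$-equivalence over close fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that $R$-equivalence on a separably rationally connected variety over a complete discretely valued field depends only on a finite truncation of the valuation ring and of a model. There is no hypothesis on the reduction or on the residue field, and the two fields being compared may have different characteristics. In a family, the length of the truncation is linear in the valuation of the discriminant. This extends to bad reduction the comparison given by Koll\'ar's specialization theorem, and transfers bounds on $R$-equivalence between $p$-adic fields and Laurent series fields.
\end{abstract}

\maketitle
\tableofcontents

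\section{Introduction}

Two rational points of a projective variety $X$ over a field $K$ are \emph{$R$-equivalent} if they are joined by a chain of $K$-morphisms $\PP^1_K\to X$. Suppose that $K$ is complete for a discrete valuation, with perfect residue field $k$. If $X$ has a smooth and separably rationally connected reduction $X_k$, Koll\'ar \cite[Theorem 2]{kol04} proved that specialization is a bijection $X(K)/R\cong X_k(k)/R$. Thus the set $X(K)/R$ does not remember the field $K$, nor even its characteristic. The problem considered in this article is whether this remains true when the reduction is bad.

The special fiber no longer suffices, and its natural replacement is the reduction of a model modulo a power $\pi^m$ of a uniformizer. Two fields with valuation rings $O$ and $O'$ are called \emph{$m$-close} if $O/\pi^m\cong O'/\pi'^m$, the basic example being $\Q_p(p^{1/m})$ and $\F_p((t))$. Following an idea of Krasner, such fields are known to share their Galois extensions of bounded ramification \cite{deligne}, their Hecke algebras of bounded level \cite{kazhdan} and the truncated N\'eron models of their tori \cite{chai-yu}.

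In each of these theorems the complexity of the objects is bounded in advance, whereas $R$-equivalence allows curves of every degree. A given very free curve survives a small enough perturbation, but the allowed size of the perturbation depends on the curve. For this reason, even over a fixed local field, the deformation argument of \cite[Introduction]{kol04} only gives upper semicontinuity of the number of classes, and continuity is raised there as a question. Changing the field adds a second difficulty. A rational curve extends to a model of $X$ only after an unbounded number of blow-ups of $\PP^1_O$. The resulting surface, whose fiber may have arbitrarily wild multiple components, has to be carried over to the other field as well.

We prove the following statement (see Corollary \ref{intrinsic}).

\begin{thm*}
Let $O$ be a complete discrete valuation ring with fraction field $K$, and let $\mcY\subset\PP^n_O$ be a flat closed subscheme whose generic fiber $X$ is smooth and separably rationally connected. There is an integer $m$ with the following property. Let $O'$ be any complete discrete valuation ring, with fraction field $K'$, endowed with an isomorphism $O/\pi^m\cong O'/\pi'^m$. Let $\mcY'\subset\PP^n_{O'}$ be a flat closed subscheme which agrees with $\mcY$ over this ring. Then its generic fiber $X'$ is smooth and separably rationally connected, and congruence of points induces a bijection
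\[
X(K)/R\cong X'(K')/R.
\]
\end{thm*}

We deduce it from a uniform result for a family over a Noetherian ring (Theorem \ref{main}). There the precision is $h^N$, where $h$ is a function vanishing on the bad fibers and $N$ depends only on the family. Taking $O'=O$ gives the continuity mentioned above, but our concern is the comparison of two different fields. The earlier results of this kind that we know of require good reduction: besides \cite{kol04}, see the work of Gille and Stavrova \cite{gs} on reductive group schemes.

The first ingredient is Proposition \ref{approx}. It states that a map from a regular arithmetic surface to the family, defined modulo a fixed power of $h$, is close to a true rational map. The power does not depend on the surface, on the map or on the field. The idea of removing obstructions by attaching rational curves, or ``teeth'', is due to Koll\'ar, Miyaoka and Mori \cite{kmm}. Its use to create poles in chosen directions is due to Graber, Harris and Starr \cite{ghs}. We take the teeth from Koll\'ar's theorem on large fields \cite{kol99} and bound their denominators uniformly. We then attach them by formal gluing, with a successive approximation in the style of Harbater, Hartmann and Krashen \cite{hhk}.

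The second ingredient is Proposition \ref{liftcurve}: every truncation of an iterated blow-up of $\PP^1_O$ lifts to the other valuation ring, with no loss of precision. The point is that the regularity of the surface forces the normal bundle of its special fiber to be globally generated.

In the last section we show that bounds on the number of $R$-equivalence classes pass from characteristic $0$ to characteristic $p$, and back when the ramification is large (Corollaries \ref{transfer} and \ref{hyper}). Our constant $N$ is not explicit, and we do not obtain the analogous comparison for Chow groups of zero-cycles (see Remark \ref{cycles}).

\section{Teeth and Frames}\label{frames}

Throughout Sections \ref{frames}--\ref{close} we work with the following data.

\begin{assu}\label{setup}
The ring $A$ is Noetherian, $h$ is an element of $A$, and $\mcX\subset\PP^n_A$ is a closed subscheme with fixed homogeneous equations. Over $A[1/h]$ it is smooth of relative dimension $d\geq1$, with separably rationally connected geometric fibers.
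\end{assu}

A \emph{chart} is one of the standard affine opens $Y=\mcX\cap\{x_i\neq0\}\subset\A^n_A$, with the dehomogenized equations. We also fix a torsor $\tilde Y\to\mcX$ under a vector bundle such that $\tilde Y$ is affine \cite[Lemme 1.5]{jou}, and a closed embedding of $\tilde Y$ in an affine space over $A$.

\begin{dfn}
An $A$-algebra $\Lambda$ is \emph{admissible} if $h$ is a non-zero-divisor in $\Lambda$ and $\Lambda$ is $h$-adically complete and separated. We write $\Lambda\langle u\rangle$ for the completed polynomial ring on a finite set of variables $u$. It is again admissible.
\end{dfn}

A discrete valuation ring over $A$ is admissible exactly when it is complete and $h$ is a non-zero element of its maximal ideal.

We need two forms of Newton's method. The first one goes back to Tougeron and Elkik \cite{elkik}. We include a proof because the independence of the constant from $\Lambda$ is essential.

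\begin{lemma}\label{newton}
Let $B$ be a Noetherian $A$-algebra and let $Z\subset\A^m_B$ be defined by a column $F$ of polynomials. Let $\delta$ be a polynomial such that $Z[1/\delta]$ is smooth over $B$, and let $a\geq1$. There is an integer $b$ with the following property. Suppose that $\Lambda$ is an admissible $B$-algebra, that $\nu>2b$, and that $z\in\Lambda^m$ satisfies
\[
F(z)\equiv0 \bmod h^\nu,\qquad \delta(z)\mid h^a .
\]
Then $z$ is congruent modulo $h^{\nu-b}$ to a point of $Z(\Lambda)$.
\end{lemma}

\begin{proof}
Let $I$ be the ideal generated by $F$ and let $J$ be the Jacobian matrix. After inverting $\delta$, the map $I/I^2\to\Omega^1_{\A^m/B}|_Z$ has a retraction. Clearing denominators, we find $l\geq1$ and a matrix of polynomials $G$ such that
\[
JGF=\delta^lF+Q,
\]
where the entries of $Q$ lie in $I^2$. Put $b=al$. The element $\delta(z)$ is a non-zero-divisor, and $t=-\delta(z)^{-l}G(z)F(z)$ lies in $h^{\nu-b}\Lambda^m$. By Taylor's formula $F(z+t)$ is congruent to $-\delta(z)^{-l}Q(z)$ modulo $h^{2\nu-2b}$. Hence it vanishes modulo $h^{2\nu-2b}$, and in particular modulo $h^{\nu+1}$. Since $\nu-b>a$, the element $\delta(z+t)$ is a unit multiple of $\delta(z)$. We can therefore iterate, and the process converges to the required point.
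\end{proof}

\begin{lemma}\label{contraction}
Let $M$ and $M'$ be $h$-adically complete and separated $A$-modules, and let $\ell\colon M\to M'$ be a linear map which is surjective modulo $h$. Let $E\colon M\to M'$ be any map preserving congruences modulo $h^t$ for all $t$. Then $\ell+hE$ has a zero.
\end{lemma}

\begin{proof}
Suppose that $(\ell+hE)(z)=h^ty$, as is the case for $z=0$ and $t=0$. Choose $z_1$ with $\ell(z_1)\equiv-y$ modulo $h$. Then $(\ell+hE)(z+h^tz_1)$ lies in $h^{t+1}M'$. The sequence obtained in this way converges to a zero.
\end{proof}

We now introduce the rational curves that will be attached.

\begin{dfn}
Let $Y$ be a chart, $\Lambda$ an $A$-algebra and $x\in Y(\Lambda)$. A \emph{tooth} at $x$ is a tuple $w=(q,p_1,\ldots,p_n)$ of polynomials in $\Lambda[s]$ such that $q(0)=1$, $p(0)=x$, and the homogeneous equations of $\mcX$ vanish identically on $w$. Here $q$ occupies the coordinate which is inverted on $Y$. The \emph{direction} of $w$ is
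\[
\xi(w)=p'(0)-q'(0)p(0)\in\Lambda^n .
\]
\end{dfn}

The direction is a tangent vector to $Y$ over $A$ at $x$: it is killed by the Jacobian matrix of the equations. If $\Lambda$ is admissible and $s\in h\Lambda$, then $q(s)$ is a unit and we get a point
\begin{equation}\label{evaluation}
w(s):=p(s)/q(s)\in Y(\Lambda),\qquad w(s)\equiv x+s\,\xi(w)\bmod s^2 .
\end{equation}

The teeth with entries of degree at most $D$ are parametrized by an affine $Y$-scheme $W_{Y,D}$ of finite type, whose coordinates over $Y$ are the non-constant coefficients. We fix a finite set $\Delta_{Y,D}$ of polynomials over $\mcO(Y)$ in these coordinates, such that the union of the opens $W_{Y,D}[1/\delta]$ for $\delta\in\Delta_{Y,D}$ is the smooth locus of $W_{Y,D}\to Y$.

\begin{rmk}\label{free}
Consider the open subscheme of $W_{Y,D}$ on which the entries, homogenized in degree $D$, have no common zero. It is the open subscheme of $\Hom_A(\PP^1,\mcX)$ formed by the maps of degree $D$ sending $0$ into $Y$. Therefore $W_{Y,D}\to Y$ is smooth at every such map $f$ which lies over $A[1/h]$ and satisfies $H^1(\PP^1,f^*T_{\mcX/A}(-1))=0$ (see \cite[II.1.7, II.3.5.4]{kol96}). This applies when $f$ is \emph{very free}, meaning that $f^*T_{\mcX/A}$ is ample.
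\end{rmk}

\begin{dfn}\label{frame}
A \emph{frame of level $a$} at a point $x\in\mcX(\Lambda)$ consists of a chart $Y$ with $x\in Y(\Lambda)$, of teeth $w_j\in W_{Y,D_j}(\Lambda)$ at $x$ with $D_j\leq a$ for $1\leq j\leq d$, and of a projection $\pr\colon\A^n\to\A^d$ onto $d$ of the coordinates. Writing $\xi_j=\xi(w_j)$, we require the following elements to divide $h^a$:
\begin{enumerate}
\item for each $j$, the element $\delta(w_j)$ for some $\delta\in\Delta_{Y,D_j}$;
\item the determinant of the matrix $\Xi$ with columns $\pr\xi_1,\ldots,\pr\xi_d$;
\item the value at $x$ of some minor of size $n-d$ of the Jacobian matrix of $Y$, taken with respect to the coordinates forgotten by $\pr$.
\end{enumerate}
\end{dfn}

A field $\kappa$ is \emph{large} if every smooth connected $\kappa$-variety with a rational point has a Zariski dense set of rational points. A field with a non-trivial henselian valuation is large \cite{pop}. The next theorem is the only place where rational connectedness enters the proof of Theorem \ref{main}.

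\begin{thm}[{\cite[Theorem 1.4]{kol99}, \cite[Theorem 23]{kol04}}]\label{kollar}
Let $X$ be a smooth projective separably rationally connected variety over a large field $\kappa$, and let $x\in X(\kappa)$. There is a very free $\kappa$-morphism $f\colon\PP^1_\kappa\to X$ with $f(0)=x$.
\end{thm}

\begin{prop}\label{uniform}
There is an integer $a\geq1$ with the following property. If $V$ is a henselian valuation ring over $A$ in which $h$ is neither zero nor a unit, then every point of $\mcX(V)$ has a frame of level $a$.
\end{prop}

\begin{proof}
Otherwise, for each $a$ there are such a ring $V_a$ and a point $x_a$ with no frame of level $a$. Let $(V,x)$ be their ultraproduct along a non-principal ultrafilter. Then $V$ is a henselian valuation ring over $A$, in which $h$ is neither zero nor a unit. The existence of a frame of a given level is a first-order condition with parameters in $A$, and a frame of level $a$ is also of every higher level. By \L o\'s's theorem, $x$ has no frame of any level. We now construct one.

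Choose a chart $Y$ with $x\in Y(V)$. Let $\mfp$ be the prime ideal $\bigcap_m h^mV$, so that $V_\mfp=V[1/h]$. The valuation rings $V_\mfp$ and $V/\mfp$ are henselian \cite[Corollary 4.1.4]{ep}, and the second one is not a field. Hence the residue field $\kappa$ of $V_\mfp$ is large. As $h$ is invertible in $\kappa$, Theorem \ref{kollar} applies to $\mcX_\kappa$ and to the image $\bar x$ of $x$.

Let $H$ be the $\kappa$-scheme of very free maps $f$ with $f(0)=\bar x$. Such maps satisfy $H^1(\PP^1,f^*T(-2))=0$, so the morphism $H\to T_{\bar x}\mcX_\kappa$ given by the derivative at $0$ is smooth. The smooth scheme $H$ has a rational point, hence a component in which rational points are dense. We can thus find very free maps $f_1,\ldots,f_d$ in $H(\kappa)$ whose derivatives at $0$ form a basis of the tangent space.

By Remark \ref{free} and Hensel's lemma, each $f_j$ lifts to a tooth $w_j$ at $x$ over $V[1/h]$. Its constant coefficients lie in $V$. After replacing $s$ by $h^rs$ with $r$ large, all its coefficients lie in $V$. This substitution changes $f_j$ by an automorphism of $\PP^1_\kappa$, so the maps remain very free with independent derivatives. Finally, choose $\pr$ so that $Y_\kappa\to\A^d_\kappa$ is \'etale at $\bar x$.

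For suitable choices of the polynomials $\delta$ and of the minor, the elements listed in Definition \ref{frame} lie in $V$ and are non-zero in $\kappa$. They are then units of $V[1/h]$, so they divide a power of $h$. This is a frame, a contradiction.
\end{proof}

We fix $a$ as in the proposition. We also fix an integer $c\geq a$ which is at least the constant $b$ of Lemma \ref{newton} in the following finitely many cases:
\begin{itemize}
\item $B=A$, the scheme $Z$ is a chart or $\tilde Y$, and $\delta=h$;
\item $B=\mcO(Y)$ for a chart $Y$, the scheme $Z$ is $W_{Y,D}$ with $D\leq a$, and $\delta\in\Delta_{Y,D}$.
\end{itemize}
For any frame of level $a$ over an admissible algebra, the matrix $h^c\Xi^{-1}$ has its entries in that algebra.

\begin{lemma}\label{useframe}
Let $\Lambda$ be admissible and let $x\in Y(\Lambda)$ be endowed with a frame of level $a$. Let $\nu>2c$, and let $y\in Y(\Lambda)$ be congruent to $x$ modulo $h^\nu$.
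\begin{enumerate}
\item If $y'\in Y(\Lambda)$ is also congruent to $x$ modulo $h^\nu$ and $\pr y=\pr y'$, then $y=y'$.
\item For each $j$ there is a tooth $w_j^y$ at $y$, of degree at most $a$, such that in $Y(\Lambda\langle s\rangle)$ we have
\[
w_j^y(h^\nu s)\equiv y+h^\nu s\,\xi_j\bmod h^{\nu+c+1}.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
For the first claim, let $z$ be the vector of the coordinates of $y-y'$ forgotten by $\pr$. Subtracting the equations which occur in the chosen minor, we get $J'z=0$ for a square matrix $J'$ whose determinant is congruent to that minor modulo $h^\nu$. As $\nu>a$, this determinant divides $h^a$. Hence $z=0$.

For the second claim, regard $\Lambda$ as an $\mcO(Y)$-algebra through $y$. The non-constant coefficients of $w_j$ satisfy the equations of $W_{Y,D_j}$ modulo $h^\nu$, and the value of $\delta$ on them still divides $h^a$. Lemma \ref{newton} gives a tooth $w_j^y$ at $y$ congruent to $w_j$ modulo $h^{\nu-c}$. By \eqref{evaluation} the required formula holds modulo $h^{2\nu-c}$, and $2\nu-c\geq\nu+c+1$.
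\end{proof}

\begin{prop}\label{closepoints}
Put $e=3c+2$. Let $O$ be an admissible discrete valuation ring with fraction field $K$. Two points of $\mcX(O)=\mcX(K)$ which are congruent modulo $h^e$ are $R$-equivalent.
\end{prop}

\begin{proof}
Let $P$ and $Q$ be the two points. Choose a frame of level $a$ at $P$, and put $\nu=2c+1$, so that $e=\nu+c+1$. Over $O\langle s_1,\ldots,s_d\rangle$ define inductively $y_0=P$ and $y_j=w_j^{y_{j-1}}(h^\nu s_j)$. Then
\[
y_d\equiv Q+h^\nu\textstyle\sum_j s_j\xi_j\bmod h^{\nu+c+1}.
\]
It follows that $h^{-\nu}\Xi^{-1}(\pr y_d-\pr Q)=s+hE(s)$ for a vector $E$ of restricted power series. By Lemma \ref{contraction} this expression vanishes at some $s\in O^d$, and then $y_d(s)=Q$ by Lemma \ref{useframe}. The points $y_{j-1}(s)$ and $y_j(s)$ are values at rational points of the map $\PP^1_K\to\mcX_K$ defined by the $j$-th tooth.
\end{proof}

\section{Approximation of Maps from Curves}

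This section is devoted to a single statement, and only the statement is used later. For an $A$-scheme $\mcC$ we denote by $\mcC_m$ its reduction modulo $h^m$.

\begin{prop}\label{approx}
Let $\nu>2c$ and $N=\nu+2c+1$. Let $O$ be an admissible discrete valuation ring, and let $\mcC$ be a regular, flat and projective $O$-scheme of pure relative dimension one. Let $S$ be a finite set of closed points of $\mcC$, and let $\gamma\colon\mcC_N\to\mcX$ be an $A$-morphism. Then there are an open subscheme $\mcU\subset\mcC$, containing $S$ and the generic points of the special fiber, and an $A$-morphism $\mcU\to\mcX$ which agrees with $\gamma$ on $\mcU_\nu$.
\end{prop}

\begin{proof}
Let $C$ be the special fiber. For an affine open $U\subset C$ we denote by $\Lambda(U)$ the ring of functions on $U$ of the formal completion of $\mcC$. It is admissible.

\emph{Step 1: frames at the generic points.} Let $\eta$ be a generic point of $C$. On a small affine neighborhood $U$ of $\eta$ the map $\gamma$ lands in a chart. Lemma \ref{newton} gives $x\in\mcX(\Lambda(U))$ congruent to $\gamma$ modulo $h^{N-c}=h^{\nu+c+1}$.

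The stalk $V=\varinjlim_{U\ni\eta}\Lambda(U)$ is a Noetherian local ring with the same completion as $\mcO_{\mcC,\eta}$ (see \cite[0, 7.6.17 and 7.6.18]{ega1}), hence a discrete valuation ring. It is henselian, because it is a filtered colimit of rings which are henselian along $h$. By Proposition \ref{uniform} the point $x$ has a frame of level $a$ over $V$. A frame involves finitely many elements and relations, so it is defined over $\Lambda(U)$ once $U$ is small enough.

We do this for each $\eta$, taking the neighborhoods irreducible, pairwise disjoint and disjoint from $S$. From here on $U$ denotes their union. The chart $Y$ and the projection $\pr$ may depend on the component of $U$, and formulas involving them are read on each component separately.

\emph{Step 2: a covering of $C$.} Choose pairwise disjoint sets $T_1,\ldots,T_d$ of closed points of $U$, each with one point on every component. Choose $f_j\in\Lambda(U)$ which vanishes on $T_j$, but neither at a point of another $T_i$ nor at a generic point of $U$. Removing finitely many points from $U$, we may assume that the zero set of $f_j$ is $T_j$. As $\mcC_1$ is Cohen--Macaulay, $f_j$ defines an effective Cartier divisor on it, which we still call $T_j$. It meets every component, so it is ample. Put
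\[
U_0=C\setminus\bigcup_iT_i,\qquad U_j=U\setminus\bigcup_{i\neq j}T_i\quad(1\leq j\leq d),\qquad U_*=U\setminus\bigcup_iT_i .
\]
These opens are affine. The opens $U_0,\ldots,U_d$ cover $C$, and any two of them meet exactly in $U_*$. We write $\Lambda_j=\Lambda(U_j)$ and $\Lambda_*=\Lambda(U_*)$.

\emph{Step 3: a family of maps on $U_0$.} Since $U_0$ is affine, the restriction of $\gamma$ to it lifts to $\tilde Y$. By Lemma \ref{newton} we obtain $y\in\tilde Y(\Lambda_0)$ whose image in $\mcX$ is congruent to $\gamma$ modulo $h^{\nu+c+1}$. Over $U_*$ this image is therefore congruent to $x$ modulo $h^{\nu+c+1}$.

Put $r=2c+1$. On the open subscheme $U_0$ of $\mcC_r$, let $\mcT$ be the coherent sheaf of tangent vectors to $\tilde Y$ at $y$, that is, the kernel of the Jacobian matrix. Since $\tilde Y\to\mcX$ is smooth, each $\xi_i$ lifts modulo $h^r$ to a section $\tilde\xi_i$ of $\mcT$ over $U_*$. Let $\mfa\subset\mcO_{\mcC_r}$ be a high power of the ideal of the finite set $C\setminus U=U_0\setminus U_*$. Then each $\tilde\xi_i$ extends to a homomorphism $\alpha_i\colon\mfa|_{U_0}\to\mcT$.

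Choose $a_1,\ldots,a_l\in\Lambda_0$ whose classes generate $\mfa(U_0)$, and vectors $\theta_{ik}$ over $\Lambda_0$ lifting $\alpha_i(a_k)$. Introduce variables $u=(u_{ik})$ and put $g_i(u)=\sum_ka_ku_{ik}$. As $\nu\geq r$, the vector
\[
y+h^\nu\textstyle\sum_{i,k}u_{ik}\theta_{ik}
\]
satisfies the equations of $\tilde Y$ modulo $h^{\nu+r}$. By Lemma \ref{newton} it is congruent modulo $h^{\nu+c+1}$ to a point of $\tilde Y(\Lambda_0\langle u\rangle)$. Let $\Gamma_0(u)$ be the image of this point in $\mcX$. It is congruent to $\gamma$ modulo $h^\nu$, and over $\Lambda_*\langle u\rangle$ it lies in $Y$. The ideal $(h^\nu)$ has square zero modulo $h^{\nu+c+1}$, so we can compute $\Gamma_0$ there by the differential of $\tilde Y\to\mcX$. This gives, over $\Lambda_*\langle u\rangle$,
\begin{equation}\label{gamma0}
\Gamma_0(u)\equiv x+h^\nu\textstyle\sum_ig_i(u)\,\xi_i\bmod h^{\nu+c+1}.
\end{equation}

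\emph{Step 4: families of teeth on $U$.} Let $v=(v_1,\ldots,v_d)$ be variables. The vector $x+h^\nu\sum_iv_i\xi_i$ satisfies the equations of $Y$ modulo $h^{2\nu}$. By Lemma \ref{newton} it is congruent modulo $h^{\nu+c+1}$ to a point $x(v)\in Y(\Lambda(U)\langle v\rangle)$. Lemma \ref{useframe} provides teeth $w_j^{x(v)}$ at $x(v)$, and we put $\Gamma_j(v,s)=w_j^{x(v)}(h^\nu s)$. Then
\begin{equation}\label{gammaj}
\Gamma_j(v,s)\equiv x+h^\nu\Big(\sum_iv_i\xi_i+s\,\xi_j\Big)\bmod h^{\nu+c+1}.
\end{equation}
Note that $\Gamma_j$ is a rational function of $s$. This will allow us to substitute for $s$ a function with poles on $T_j$.

\emph{Step 5: matching the maps on $U_*$.} For an integer $\mu\geq0$, consider the complete $A$-module
\[
M=\Lambda_0^{dl}\oplus\bigoplus_{j=1}^d\big(\Lambda_j^d\oplus f_j^{-\mu}\Lambda_j\big),
\]
whose elements we write as $z=(u,(v^{(j)},s_j)_j)$. Each $f_j$ is a unit of $\Lambda_*$, so all the entries of $z$ restrict to elements of $\Lambda_*$. By \eqref{gamma0} and \eqref{gammaj} we have in $\Lambda_*^d$
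\[
h^{-\nu}\,\Xi^{-1}\big(\pr\Gamma_0(u)-\pr\Gamma_j(v^{(j)},s_j)\big)=\ell_j(z)+hE_j(z),
\]
where $E_j$ is a vector of restricted power series over $\Lambda_*$, and the entries of $\ell_j(z)$ are
\[
\ell_j(z)_i=
\begin{cases}
g_i(u)-v_i^{(j)}&\text{if } i\neq j,\\
g_i(u)-v_i^{(i)}-s_i&\text{if } i=j.
\end{cases}
\]

We claim that $\ell=(\ell_j)\colon M\to\Lambda_*^{d^2}$ is surjective modulo $h$ when $\mu$ is large. The unknowns attached to different indices $i$ are independent, so we may fix $i$. On $\mcC_1$ consider the coherent sheaf $\mcF=(\mfa\mcO_{\mcC_1})(\mu T_i)$. Its sections over $U_0$ are the classes of the elements $g_i(u)$. Its sections over $U_j$ are the classes of the elements of $\Lambda_j$ if $j\neq0,i$, and of $f_i^{-\mu}\Lambda_i$ if $j=i$.

Given $\varepsilon_1,\ldots,\varepsilon_d\in\Lambda_*/h=\mcF(U_*)$, put $\varepsilon_0=0$. The differences $\varepsilon_j-\varepsilon_k$ form a \v Cech cocycle for the covering $U_0,\ldots,U_d$. As $T_i$ is ample, we have $H^1(\mcC_1,\mcF)=0$ for large $\mu$. Hence there are $\sigma_j\in\mcF(U_j)$ with $\sigma_0-\sigma_j=\varepsilon_j$ for all $j$, and this proves the claim.

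By Lemma \ref{contraction} there is $z\in M$ such that $\pr\Gamma_0(u)=\pr\Gamma_j(v^{(j)},s_j)$ for all $j$. By Lemma \ref{useframe} we conclude that
\begin{equation}\label{match}
\Gamma_0(u)=\Gamma_j(v^{(j)},s_j)\quad\text{in }Y(\Lambda_*),\qquad 1\leq j\leq d.
\end{equation}

\emph{Step 6: algebraization.} On the formal open $U_0$, the point $\Gamma_0(u)$ is given by a line bundle with $n+1$ generating sections satisfying the equations of $\mcX$. On $U_j$, let $(q,p)$ be the tooth $w_j^{x(v)}$ specialized at $v=v^{(j)}$. Its entries are polynomials over $\Lambda_j$ of degree at most $a$. Hence the elements
\[
f_j^{\mu a}q(h^\nu s_j),\quad f_j^{\mu a}p_1(h^\nu s_j),\quad\ldots,\quad f_j^{\mu a}p_n(h^\nu s_j)
\]
lie in $\Lambda_j$. We view them as $n+1$ sections of the trivial bundle. They also satisfy the equations of $\mcX$.

Over $U_*$, each of these $d+1$ line bundles is trivialized by the section corresponding to the coordinate inverted on $Y$. In these trivializations all the sections agree, by \eqref{match}. They therefore glue to a line bundle with $n+1$ sections on the formal completion of $\mcC$. By Grothendieck's existence theorem \cite[5.1.4]{ega3} these data come from $\mcC$, and the equations of $\mcX$ still hold. Let $\mcU$ be the open set where the sections generate, with the points of the $T_j$ removed. It meets $C$ exactly in $U_0$, which contains $S$, and the resulting morphism $\mcU\to\mcX$ agrees with $\gamma$ modulo $h^\nu$.
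\end{proof}

\begin{rmk}
The complexity of $\mcC$ and of $\gamma$ affects the ideal $\mfa$ and the integer $\mu$, hence the degree of the new curve. It has no effect on the precision.
\end{rmk}

\section{Comparison over Close Fields}\label{close}

In order to apply Proposition \ref{approx} over a second valuation ring, we need a surface over that ring. Transporting the centers of the blow-ups one at a time may lose precision at each step. We deform the whole truncated surface instead.

\begin{prop}\label{liftcurve}
Let $O$ and $O'$ be complete discrete valuation rings with uniformizers $\pi$ and $\pi'$, and fix an isomorphism $O/\pi^m\cong O'/\pi'^m$ with $m\geq2$. Let $\mcC$ be obtained from $\PP^1_O$ by finitely many blow-ups at closed points. There are a regular, flat and projective $O'$-scheme $\mcC'$, whose generic fiber is a projective line, and an isomorphism
\[
\mcC\otimes O/\pi^m\cong\mcC'\otimes O'/\pi'^m
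\]
over the given one. Every section of $\mcC$ is congruent, through this isomorphism, to a section of $\mcC'$.
\end{prop}

\begin{proof}
Let $k$ be the common residue field, of characteristic $p\geq0$, and let $C$ be the special fiber of $\mcC$. Blowing up a closed point of a regular surface does not change the cohomology of the structure sheaf. Thus $R\Gamma(\mcC,\mcO)=O$, and by base change
\begin{equation}\label{genuszero}
H^0(C,\mcO_C)=k,\qquad H^1(C,\mcO_C)=0.
\end{equation}

We first construct a flat projective lift $\mcC'$. If $p$ is a uniformizer of $O$, then $O$ is a Cohen ring. It is formally smooth over $\Z_p$, so the map $O\to O'/\pi'^m$ lifts to $O\to O'$ (see \cite[\S\S28--29]{matsumura}). In this case we take $\mcC'=\mcC\otimes_OO'$.

Suppose now that $p\in\pi^2O$, so that $O/\pi^2$ is an algebra over the prime field of $k$. Embed $\mcC$ in some $\PP^r_O$. Both schemes are regular and flat over $O$, so $C\subset\PP^r_k$ is a local complete intersection. We claim that its normal bundle $\mcN$ is globally generated.

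There are two sources of global sections of $\mcN$. The first one is given by the vector fields on $\PP^r_k$. For the second one, let $\partial\colon O\to k$ be any derivation over $\Z$. It defines a ring homomorphism $O\to k[\epsilon]/(\epsilon^2)$, and the base change of $\mcC$ along it is an embedded first order deformation of $C$. The associated section of $\mcN$ sends a local equation $f$ of $\mcC$ to the polynomial $f^\partial$ obtained by applying $\partial$ to its coefficients.

Suppose that these sections fail to generate $\mcN$ at a closed point $y$. Work in a standard open $\Spec O[z_1,\ldots,z_r]$ containing $y$. Let $\mfm$ be the maximal ideal of $y$, let $\kappa$ be its residue field, and let $I$ be the ideal of $\mcC$. The dual of $\mcN\otimes\kappa$ is $I/\mfm I$. So there is $f\in I\setminus\mfm I$ such that all the partial derivatives $\partial f/\partial z_i$ and all the polynomials $f^\partial$ vanish at $y$. This means that $df$ is zero in
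\[
\Omega^1_{O[z]/\Z}\otimes\kappa=\big((\Omega^1_{O/\Z}\otimes_Ok)\otimes_k\kappa\big)\oplus\bigoplus_i\kappa\,dz_i .
\]
The ring $O[z]/\mfm^2$ is an algebra over the prime field, over which $\kappa$ is formally smooth. Hence the differential is injective on $\mfm/\mfm^2$ \cite[Theorems 25.2 and 26.9]{matsumura}, and $f$ lies in $\mfm^2$. On the other hand, $I/\mfm I\to\mfm/\mfm^2$ is injective because $\mcC$ is regular. This contradiction proves the claim.

Since $C$ has dimension one, the claim and \eqref{genuszero} give $H^1(C,\mcN)=0$. For a local complete intersection this group contains the obstructions to embedded deformations \cite[I.2]{kol96}. The Hilbert scheme of $\PP^r_\Z$ is therefore smooth over $\Z$ at the point defined by $C$. Its $O'/\pi'^m$-valued point given by $\mcC\otimes O/\pi^m$ then lifts to $O'$, and this defines $\mcC'$.

It remains to check the properties of $\mcC'$, in either case. Its local rings at closed points have dimension two, by flatness. As $m\geq2$, they have the same embedding dimension as those of $\mcC$. Hence $\mcC'$ is regular. A section of the regular scheme $\mcC$ meets $C$ at a smooth point \cite[3.1, Proposition 2]{blr}. The flat scheme $\mcC'$ is smooth at that point, so the truncated section lifts to $O'$. Finally, \eqref{genuszero} implies that the generic fiber of $\mcC'$ is a regular projective curve with $h^0(\mcO)=1$ and $h^1(\mcO)=0$. It has a rational point by what we just proved, so it is a projective line.
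\end{proof}

We can now prove the main theorem. We keep Assumption \ref{setup} and the constant $c$ of Section \ref{frames}.

\begin{thm}\label{main}
Put $e=3c+2$ and $N=5c+3$. Let $O$ and $O'$ be complete discrete valuation rings over $A$ in which $h$ is neither zero nor a unit, with fraction fields $K$ and $K'$. For every isomorphism of $A$-algebras $O/h^N\cong O'/h^N$ there is a unique bijection
\[
\mcX(K)/R\xrightarrow{\ \sim\ }\mcX(K')/R
\]
which sends the class of $P$ to the class of $P'$ whenever $P$ and $P'$ have the same image in $\mcX(O/h^e)=\mcX(O'/h^e)$.
\end{thm}

\begin{proof}
Let $P$ be in $\mcX(K)=\mcX(O)$. Its reduction is a point of a chart with values in $O'/h^N$. By Lemma \ref{newton} there is $P'\in\mcX(O')$ congruent to $P$ modulo $h^{N-c}$, hence modulo $h^e$. By Proposition \ref{closepoints}, all the points of $\mcX(O')$ congruent to $P$ modulo $h^e$ are $R$-equivalent. We obtain a map $\tau\colon\mcX(K)\to\mcX(K')/R$.

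Let $f\colon\PP^1_K\to\mcX_K$ be a morphism with $f(0)=P$ and $f(\infty)=Q$. We show that $\tau(P)=\tau(Q)$. After finitely many blow-ups of $\PP^1_O$ at closed points, $f$ extends to a morphism $\mcC\to\mcX$ \cite[Theorem 9.2.7]{liu}. The points $0$ and $\infty$ extend to sections of $\mcC$.

The ring $O/h^N$ has length at least two. Proposition \ref{liftcurve} therefore provides a regular model $\mcC'$ of $\PP^1_{K'}$, an $A$-isomorphism $\mcC'_N\cong\mcC_N$, and sections $\sigma_0$ and $\sigma_\infty$ of $\mcC'$ congruent to the two given ones. In particular we have an $A$-morphism
\[
\gamma\colon\mcC'_N\cong\mcC_N\longrightarrow\mcX .
\]
We apply Proposition \ref{approx} to it with $\nu=e$, noting that $N=e+2c+1$, and with $S$ the set of closed points of $\sigma_0$ and $\sigma_\infty$. The open set $\mcU$ contains both sections. Their images in $\mcX(O')$ are congruent to $P$ and to $Q$ modulo $h^e$. They are $R$-equivalent, because the map on $\mcU_{K'}$ extends to $\PP^1_{K'}$. Hence $\tau(P)=\tau(Q)$.

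It follows that $\tau$ factors over $\mcX(K)/R$. Exchanging $O$ and $O'$ gives a map in the other direction. Both maps are described by the same congruence, so they are inverse to each other. Uniqueness holds because every $P$ is congruent to some $P'$.
\end{proof}

\begin{rmk}\label{unit}
The requirement that $h$ is not a unit costs nothing. Replace $A$ by $A[t]$ and $h$ by $th$, and send $t$ to corresponding uniformizers. We obtain a constant $N$, depending only on the family, such that the comparison holds as soon as $h\neq0$ in $O$ and there is an $A$-isomorphism
\[
O/\pi^m\cong O'/\pi'^m,\qquad m=N\cdot(v(h)+1).
\]
Here $v$ is the normalized valuation of $O$. Since $m>v(h)$, the element $h$ has the same valuation in $O'$.
\end{rmk}

\begin{rmk}
The linear growth of $m$ is optimal. Let $p$ be odd and let $\epsilon\in\Z_p^\times$ be a non-square. The conic $x^2-\epsilon y^2=p^iz^2$ over $\Q_p$ has a rational point exactly when $i$ is even, while the equations for $i$ and $i+1$ agree modulo $p^i$.
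\end{rmk}

\begin{rmk}\label{cycles}
Proposition \ref{approx} holds in every genus. In the proof of Proposition \ref{liftcurve}, however, we only control the obstruction group as a quotient of a sum of copies of $H^1(C,\mcO_C)$. Rational equivalence of zero-cycles involves curves of arbitrary genus, so our argument does not compare the Chow groups over $K$ and $K'$.
\end{rmk}

\section{Change of Characteristic}

We first derive the statement of the introduction, in which no family is given.

\begin{cor}\label{intrinsic}
Let $O$ be a complete discrete valuation ring with fraction field $K$, and let $\mcY\subset\PP^n_O$ be a flat closed subscheme with smooth separably rationally connected generic fiber $X$. There are integers $m\geq m_0$ with the following property. Let $O'$ be a complete discrete valuation ring with fraction field $K'$ and with an isomorphism $O/\pi^m\cong O'/\pi'^m$. Let $\mcY'\subset\PP^n_{O'}$ be a flat closed subscheme agreeing with $\mcY$ over this ring. Then its generic fiber $X'$ is smooth and separably rationally connected, and there is a unique bijection $X(K)/R\cong X'(K')/R$ matching the points which are congruent modulo $\pi^{m_0}$.
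\end{cor}

\begin{proof}
We may assume that $d=\dim X$ is positive. The scheme $\mcY$ defines a map from $\Spec O$ to the Hilbert scheme of $\PP^n_\Z$. Let $\Spec A_0$ be an affine open containing the image of the closed point. The locus where the fiber of the universal family is smooth of dimension $d$ and separably rationally connected is open \cite[IV.3.11]{kol96}. Choose $h_0\in A_0$, non-zero in $K$, such that $\Spec A_0[1/h_0]$ lies in this locus.

Put $A=A_0[t]$ and $h=th_0$, and send $t$ to $\pi$. The universal family over $A$ satisfies Assumption \ref{setup}. Let $e$ and $N$ be as in Theorem \ref{main}, and put $m_0=e\,v(h)$ and $m=N\,v(h)$.

The map from $\Spec O'$ to the Hilbert scheme defined by $\mcY'$ agrees with the previous one on the truncation. It therefore factors over $\Spec A_0$. Sending $t$ to a lift of the class of $\pi$, we make $O'$ an $A$-algebra, and the given isomorphism is $A$-linear. As $v(h)<m$, the element $h$ has the same finite valuation in $O'$. Hence $X'$ is smooth and separably rationally connected, and $O/h^N\cong O'/h^N$. Theorem \ref{main} applies.
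\end{proof}

When the parameter space is smooth over $\Z$, as it is for complete intersections of given degrees, the second variety always exists.

\begin{cor}\label{transfer}
Under Assumption \ref{setup}, suppose that $A$ is smooth over $\Z$, and let $N$ be as in Remark \ref{unit}. Let $O$ be a complete discrete valuation ring over $A$ in which $h\neq0$, with fraction field $K$ and residue field $k$ of characteristic $p>0$.
\begin{enumerate}
\item Suppose that $K$ has characteristic $p$. There is a complete discrete valuation ring $O'$ over $A$, with residue field $k$ and fraction field $K'$ of characteristic $0$, such that $h\neq0$ in $O'$ and $\mcX(K)/R\cong\mcX(K')/R$.
\item Suppose that $K$ has characteristic $0$ and that $v(p)\geq N(v(h)+1)$. There is a homomorphism $A\to k[[t]]$, not killing $h$, such that $\mcX(K)/R\cong\mcX(k((t)))/R$.
\end{enumerate}
In particular, a bound on the number of $R$-equivalence classes which holds for all these fibers over all $p$-adic fields holds for those over $\F_q((t))$ as well, for every power $q$ of $p$.
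\end{cor}

\begin{proof}
Put $m=N(v(h)+1)$. In both cases $O/\pi^m$ is an $\F_p$-algebra, so it is isomorphic to $k[t]/(t^m)$ by Cohen's structure theorem. In the first case take $O'=C(k)[t]/(t^m-p)$, where $C(k)$ is a Cohen ring of $k$. In the second case take $O'=k[[t]]$. Then $O'/t^m\cong O/\pi^m$. The resulting map $A\to O'/t^m$ lifts to $O'$ by smoothness, and Remark \ref{unit} applies.
\end{proof}

We end with an example in the second direction. The field $\F_q((t))$ is $C_2$, while $p$-adic fields are not in general \cite{terjanian}. A consequence of the $C_2$ property for $R$-equivalence nonetheless passes to sufficiently ramified $p$-adic fields. The argument with two lines used below is classical (compare \cite{pirutka}).

\begin{cor}\label{hyper}
Let $D\geq2$ and $n\geq D(2D^2+1)/3$. Let $h$ be an integral polynomial in the coefficients of a form of degree $D$ in $n+1$ variables, such that the hypersurface is smooth and separably rationally connected wherever $h\neq0$. There is an integer $N$ with the following property. If $K$ is a finite extension of $\Q_p$ and $F$ is such a form over its ring of integers, with
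\[
N\cdot\big(v(h(F))+1\big)\leq v(p),
\]
then the hypersurface $F=0$ has exactly one $R$-equivalence class over $K$.
\end{cor}

\begin{proof}
By Corollary \ref{transfer} it suffices to treat a hypersurface $F=0$ over $\F_q((t))$. Over this field, forms of degrees $d_i$ in more than $\sum d_i^2$ variables have a common non-trivial zero \cite{lang}. In particular the hypersurface has a rational point.

Let $P$ and $Q$ be rational points. The identities $F(\lambda P+z)=F(\lambda Q+z)=0$ in the variable $\lambda$ amount to one equation of degree $D$ in $z$, and two equations of each degree $1,\ldots,D-1$. The sum of the squares of these degrees is $D(2D^2+1)/3<n+1$, so there is a non-zero solution $z$. Each of $P$ and $Q$ is either equal to $z$ or joined to it by a line in the hypersurface. Hence $P$ and $Q$ are $R$-equivalent.
\end{proof}

\end{document}
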